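\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}

\begin{document}

\title{Groups, Laws, and H\"older Derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A {\em law} of a group is a nonempty reduced word, in any number of variables, that becomes trivial under every substitution of group elements. Solvable groups satisfy laws, and groups containing non-Abelian free subgroups do not. Among linear groups, the Tits alternative leaves nothing in between, up to finite index. For diffeomorphisms of the interval that alternative fails even in class $C^\infty$ \cite{GS}, but a weak form of it may survive.

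\medskip
\noindent{\bf Question (i).} In which regularity classes is every group of diffeomorphisms of the interval that satisfies a law solvable?
\medskip

Navas proved that this holds for real-analytic diffeomorphisms \cite[Theorem A]{laws}. He conjectured that it remains true in class $C^{1+\alpha}$, and left the $C^1$ case open. Akhmedov \cite{akh-fixed} obtained a stronger conclusion, in terms of girth, for groups of diffeomorphisms whose nontrivial elements have finitely many fixed points. The answer is also positive for piecewise-linear groups, by work of Bleak \cite{bleak} and Akhmedov \cite{akh-PL}. In class $C^{1+\alpha}$, finitely-generated groups without free subsemigroups are virtually nilpotent \cite{growth}, which takes care of semigroup laws.

Two difficulties appear outside the analytic setting. First, supports can be nested to any depth, and there are solvable groups of $C^\infty$ diffeomorphisms of every derived length. Second, below class $C^2$ the iterates of a diffeomorphism may have unbounded distortion on a wandering interval, and the theorems of Denjoy and Kopell fail (see \cite{DKN}). In this work we prove the conjecture for every $\alpha>0$, with no assumption on fixed points or on finite generation.

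\section{Some results}

\noindent{\bf (a) Laws in class $C^{1+\alpha}$.} Fix $0<\alpha\le1$. Let $\Diff^{1+\alpha}_+([0,1))$ be the group of increasing $C^1$ diffeomorphisms of $[0,1)$ whose derivative is $\alpha$-H\"older on compact sets. It contains $\Diff^{1+\alpha}_+([0,1])$. Let $k\ge2$ be the least integer such that $\alpha(1+\alpha)^{k-2}\ge1$.

\medskip
\noindent{\bf Theorem A.} {\em Every subgroup of $\Diff^{1+\alpha}_+([0,1))$ or of $\Diff^{1+\alpha}_+(\mathrm S^1)$ that satisfies a law is solvable. If the law has length $n$, the derived length is at most $k^{kn^2}+2$ for the interval, and at most $k^{kn^2}+3$ for the circle.}
\medskip

The bound must depend on $n$: an iterated wreath product of $m$ copies of $\Z$ embeds into $\Diff^\infty_+([0,1])$, has derived length $m$, and satisfies a law of length $4^m$. We do not claim that our bound is close to optimal. Our proof also uses differentiability at one endpoint, so it leaves the following open.

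\medskip
\noindent{\bf Question (ii).} Does Theorem A hold on the open interval? For fixed $\alpha$, is the derived length $O(\log n)$?
\medskip

\noindent{\bf (b) The dynamics of groups satisfying laws.} A {\em component} of a group acting on an interval is a connected component of the complement of its set of global fixed points. The next result is a main step towards Theorem A. For solvable groups, it was proved in class $C^1$ on the closed interval by Brum, Matte Bon, Rivas and Triestino \cite{BMRT-solv}.

\medskip
\noindent{\bf Theorem B.} {\em Let $H$ be a finitely-generated subgroup of $\Diff^{1+\alpha}_+([0,1))$ that satisfies a law. On each of its components, either $H$ preserves a nonzero Radon measure, or its action is conjugate to a minimal action on $\R$ by affine maps.}
\medskip

\noindent{\bf (c) The role of the exponent.} A combination of known results shows that the hypothesis of Theorem A cannot be relaxed, even by letting $\alpha$ depend on the element.

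\medskip
\noindent{\bf Proposition C.} {\em The group $\bigcup_{\alpha>0}\Diff^{1+\alpha}_+([0,1])$ has a subgroup that satisfies the law $[a^5,b^5]=id$ and is not virtually solvable.}
\medskip

Thus the bound in Theorem A must depend on $\alpha$ as well. Moreover, the theorem fails in class $C^1$, and for every modulus of continuity that is weaker than all the H\"older ones.

We prove these statements in reverse order. Laws are ruled out by a variant of an argument of Ab\'ert \cite{abert}, which needs large stabilizers of finite sets. We produce elements of these stabilizers by a pigeonhole argument near an endpoint, an idea due to Akhmedov \cite{akh-zass}. The exponential growth needed for it comes from the nesting lemma of \cite{growth,KKR}. The main point is that, with these tools, a suitable notion of largeness passes from a group to a stabilizer (Lemmas \ref{inherit1} and \ref{inherit2}). This avoids any distortion estimate along the word that defines the law.

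\section{An Example}

We prove Proposition C. Bachmuth, Mochizuki and Walkup \cite{BMW} constructed a locally finite, non-solvable group of exponent $5$. Hence there are finite groups $Q_j$ of exponent $5$ whose derived lengths tend to infinity. Write $Q_j=F/N$, with $F$ free of finite rank, and let $\Gamma_j:=F/[N,N]$. This group is solvable, virtually Abelian, and satisfies $[a^5,b^5]=id$.

It is also locally indicable. Indeed, let $P$ be a nontrivial subgroup. If $P$ lies in the free Abelian group $N/[N,N]$, it maps onto $\Z$. Otherwise its image $M/N$ in $Q_j$ maps onto $\Z/5\Z$. As $M$ is free, the resulting map $M\to\Z/5\Z$ lifts to a homomorphism $M\to\Z$. The lift kills $[N,N]$ and is nontrivial on $P$.

Therefore $\Gamma_j$ is left-orderable, and it acts faithfully on $[0,1]$ by homeomorphisms that are trivial near the endpoints (see \cite{DNR}). By Parkhe's theorem \cite{parkhe}, every action of a finitely-generated virtually nilpotent group on $[0,1]$ is conjugate to a $C^{1+\alpha}$ action for some $\alpha>0$. Rescaling these actions into disjoint intervals embeds $\bigoplus_j\Gamma_j$ into $\bigcup_{\alpha>0}\Diff^{1+\alpha}_+([0,1])$. This group satisfies the law. It has solvable subgroups of unbounded derived length, so it is not virtually solvable. $\hfill\square$

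\section{Towers and Stabilizers}

From now on, $\Gamma$ is a subgroup of $\Diff^{1+\alpha}_+([0,1))$ satisfying a law $W$ of length $n$. Unless stated otherwise, all groups are subgroups of $\Gamma$. We write $L^{(i)}$ for the derived series of $L$, and we set
$$\ell:=k^k,\qquad d:=\ell^{\,n^2}.$$
An element $g$ {\em displaces} an interval $J$ if $g(J)\cap J=\emptyset$. A finitely-generated group has {\em exponential growth on} an invariant set $X$ if its image in the permutation group of $X$ has exponential growth.

\subsection{Two types of actions}

Let $L$ be finitely generated and let $I$ be a component of $L$. We use the classification of \cite[Th.~7.1]{DKNP} (see also \cite[Th.~3.5.19]{DNR} and \cite[\S4]{laws}). Actions of type II induce circle actions with no invariant probability measure. By Margulis' theorem \cite{margulis}, they force a non-Abelian free subgroup, so they do not occur here. Two types remain.

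\medskip
\noindent{\em Type I.} There is a nonzero invariant Radon measure $\mu$ on $I$. The translation number is then a nontrivial homomorphism $L\to\R$, whose kernel consists of the elements with a fixed point in $I$. These elements fix $\supp(\mu)$ pointwise, and all others displace every component of $I\setminus\supp(\mu)$. In particular, $L^{(1)}$ fixes $\supp(\mu)$. (See \cite[\S2.2.5]{book}.)

\medskip
\noindent{\em Type III.} There is no such measure. Then there is a unique minimal nonempty closed invariant set $\Lambda\subset I$. It is perfect, and the action is {\em contracting}: every compact subinterval of $I$ can be mapped into any open interval that meets $\Lambda$. Collapsing the gaps of $\Lambda$ gives a minimal contracting action on $\R$.

\medskip
In type III, let $V\subset I$ be a compact interval whose interior meets $\Lambda$. Some $u,v\in L$ map $V$ to disjoint subintervals of $V$. The $2^j$ positive words of length $j$ in $u,v$ then send $V$ to pairwise disjoint intervals. Hence $L$ has exponential growth on every orbit in $I$, and also on the collapsed line.

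We say that a group is {\em resilient at} $x$ if some finitely-generated subgroup is of type III on a component containing $x$. Otherwise, it is {\em Conradian at} $x$.

\subsection{Towers}

A {\em block} for $L$ is a nonempty open interval that each element of $L$ either preserves or displaces. A {\em tower of height $m$} for $L$ is a sequence of nonempty open intervals $J_0\supset J_1\supset\cdots\supset J_m$ such that, for each $i\ge1$, some element of $L$ preserves $J_{i-1}$ and displaces $J_i$. We call $J_0$ its top and $J_m$ its bottom. It is a {\em block tower} if all the $J_i$ are blocks for $L$. An element that preserves a block also preserves every block containing it.

\begin{lem}\label{toblocks}
{\em Each of the following conditions implies that $L$ has a block tower of height $m$.

\noindent (i) $L$ is Conradian at $x$ and has a tower of height $m+1$ whose bottom contains $x$.

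\noindent (ii) $L^{(m+2)}$ moves $x$, and every finitely-generated $M\le L$ such that $M^{(2)}$ moves $x$ is of type I on its component containing $x$.}
\end{lem}

\noindent{\bf Proof.} Let $J$ be a component of a finitely-generated group $M$, and suppose that $\langle M,u\rangle$ is of type I on its component $C\supset J$. Then $u$ preserves or displaces $J$. This is clear if $C=J$. Otherwise $M$ has a fixed point in $C$, so it fixes the support of the invariant measure. Then $J$ lies in a gap of this support, and $u$, whose translation number must be nonzero, displaces that gap.

In case (i), let $g_i$ preserve $J_{i-1}$ and displace $J_i$. The component $C_i$ of $g_i$ containing $x$ satisfies $J_i\subset C_i\subset J_{i-1}$, and it is a block by the remark above. Thus $C_1\supset\cdots\supset C_{m+1}$ is a block tower.

In case (ii), choose successively finitely-generated subgroups $L_0,\dots,L_m$ of $L$ such that $L_{i+1}\le L_i^{(1)}$ and $L_i^{(m+2-i)}$ moves $x$. The component $C_i$ of $L_i$ containing $x$ is a block for $L$, by the same remark. For $i<m$, the group $L_{i+1}$ fixes the support of an $L_i$-invariant measure on $C_i$, so some element of $L_i$ displaces $C_{i+1}$. $\hfill\square$

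\subsection{A criterion to rule out laws}

The next lemma adapts Ab\'ert's argument \cite{abert}. The difference is that we only need some point of each orbit to be moved by the next stabilizer.

\begin{lem}\label{abert}
{\em Let an arbitrary group $G$ act on a set $\Omega$. Let $\C_0\neq\emptyset,\C_1,\dots,\C_n$ be families of pairs $(L,x)$, where $L\le G$ and $x\in\Omega$ is not fixed by $L$. Assume that each family is invariant under the maps $(L,x)\mapsto(gLg^{-1},g(x))$, $g\in G$. Assume also that for all $j<n$, all $(L,x)\in\C_j$ and all $F\subset\Omega$ with $|F|\le n$, there is $(L^*,x^*)\in\C_{j+1}$ such that $x^*\in Lx$ and $L^*$ fixes $F$ pointwise. Then $G$ satisfies no law of length $n$.}
\end{lem}

\noindent{\bf Proof.} Let $s_n\cdots s_1$ be a reduced word, and take $(L_0,x_0)\in\C_0$. Given values of the variables, put $x_i:=s_i\cdots s_1(x_0)$. We find by induction on $j$ values for which there is a pair $(L_j,x_j)\in\C_j$ such that $L_j$ fixes $x_0,\dots,x_{j-1}$.

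Suppose this is done for $j<n$, and let $s$ be the current value of the letter $s_{j+1}$. Apply the hypothesis to $(sL_js^{-1},s(x_j))$. We get $h\in L_j$ and $(L_{j+1},sh(x_j))\in\C_{j+1}$ such that $L_{j+1}$ fixes $x_0,\dots,x_j$. Change the value of the corresponding variable so that $s_{j+1}$ takes the value $sh$.

This does not change $x_0,\dots,x_j$. Indeed, let $i\le j$. If $s_i=s_{j+1}$ as letters, then $sh(x_{i-1})=s(x_{i-1})=x_i$. If $s_i=s_{j+1}^{-1}$, then $i<j$ because the word is reduced, so $sh(x_i)=s(x_i)=x_{i-1}$. This completes the induction. Finally, $L_n$ fixes $x_0$ and moves $x_n$, so $x_n\ne x_0$. $\hfill\square$

\subsection{Elements close to the identity}

A sequence $(h_j)$ is {\em infinitesimal at} $q$ if there are positive numbers $r_j\to0$ such that
$$|h_j(q)-q|=o(r_j)\qquad\mbox{and}\qquad\sup_{|y-q|\le r_j}|Dh_j(y)-1|\to0.$$
This notion is invariant under $C^1$ changes of coordinates. A point $q$ is {\em rigid} for $L$ if every sequence in $L$ that is infinitesimal at $q$ eventually fixes $q$. All points in the $L$-orbit of a rigid point are rigid, for $L$ and for its subgroups.

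The proof of the next statement refines the counting in \cite{akh-zass}.

\begin{prop}\label{count}
{\em Let $L$ be finitely generated, with exponential growth on a set $X$. Let $F$ be a finite subset of a component $I$ of $L$. Then there is a sequence in $L$ that is infinitesimal at every point of $F$ and all of whose terms act nontrivially on $X$.}
\end{prop}

\noindent{\bf Proof.} Translate the coordinate so that the left endpoint of $I$ is $0$. Let $[a,b]\subset I$ contain $F$ in its interior, and let $S$ be a finite symmetric generating set. The map $\psi(y):=\min_{s\in S}s(y)$ is a homeomorphism of $I$ with $\psi(y)<y$, so $\psi^j(b)\to0$. By symmetry of $S$, we have $s\le\psi^{-1}$ for all $s\in S$.

Given a large integer $R$, choose $u=s_{2R}\cdots s_1$, with $s_i\in S$, such that $s_j\cdots s_1(b)=\psi^j(b)$ for all $j\le2R$. Consider the words $g=vu$, where $v$ has length at most $R$. If $g_j$ is the product of the first $j$ letters of $g$ to be applied, then
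$$g_j\big((0,b]\big)\subset\big(0,\psi^{\min(j,R)}(b)\big].$$
For $s\in S$, the quantity $yDs(y)/s(y)$ is continuous and positive on $(0,b]$, and tends to $1$ as $y\to0$. It is multiplicative under composition. Hence there are numbers $M=M_R\ge R$, with $M=e^{o(R)}$, such that for all these words,
\begin{equation}\label{subexp}
M^{-1}\le\frac{Dg_j(y)}{g_j(y)}\le M\qquad\mbox{for all $j$ and all }y\in[a,b].
\end{equation}
In particular, $Dg_j\le M$ on $[a,b]$. Put $r:=M^{-1-2/\alpha}$. By the H\"older condition on $[0,b]$, for $q\in F$ the oscillation of $\log Dg$ on $[q-3r,q+3r]$ is $O(R(Mr)^\alpha)=O(1/R)$.

The numbers $\log g(q)$ and $\log Dg(q)$, for $q\in F$, are all $O(R)$. Up to precision $r/M^2$, there are thus only $e^{o(R)}$ possibilities for their list. On the other hand, the words $v$ induce exponentially many permutations of $X$. So, for $R$ large, there are $g=vu$ and $\bar g=\bar vu$ that act differently on $X$ and whose lists agree up to $r/M^2$. By (\ref{subexp}),
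$$|g(q)-\bar g(q)|\le\frac{2r}{M^2}\,\bar g(q)\le\frac{2r}{M}\,D\bar g(q).$$
Moreover, both $Dg$ and $D\bar g$ equal $(1+o(1))D\bar g(q)$ on $[q-3r,q+3r]$. It follows that $h_R:=\bar g^{-1}g$ maps $[q-r,q+r]$ into $[q-3r,q+3r]$ with derivative $1+o(1)$, and that $|h_R(q)-q|=o(r)$. $\hfill\square$

\begin{cor}\label{stab}
{\em Let $L$ be finitely generated, with exponential growth on $X$. Let $z$ be a block for $L$, or a rigid point, or a finite tuple of rigid points lying in one component of $L$. Then $\Stab_L(z)$ acts nontrivially on $X$.}
\end{cor}

\noindent{\bf Proof.} We may assume that $L$ does not preserve $z$, so that $z$ lies in a component of $L$. For rigid points, apply Proposition \ref{count} directly. For a block, apply it to one point of $z$: an element that moves this point little enough cannot displace $z$. $\hfill\square$

\section{A Law Bounds the Height of Block Towers}

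\subsection{High towers force exponential growth}

We start with a case of the nesting lemma of Navas \cite{growth} and Kim, Koberda and Rivas \cite[Lemma 3.4]{KKR}. We recall its short proof.

\begin{lem}\label{nest}
{\em Let $J_1\supset\cdots\supset J_k$ be nonempty open intervals, let $g$ displace $J_1$, and let $S\subset\Gamma$ be finite. It cannot happen that, for all $j\in\Z$ and all $2\le i\le k$, some element of $S$ preserves $g^j(J_{i-1})$ and displaces $g^j(J_i)$.}
\end{lem}

\noindent{\bf Proof.} Suppose it does. Inverting $g$ if necessary, we may assume that the disjoint intervals $g^j(J_1)$, $j\ge0$, lie in a compact subset of $[0,1)$. If $s\in S$ preserves an interval $A$ in this set, then $Ds=1$ somewhere in $A$, so $|s(y)-y|\le C|A|^{1+\alpha}$ on $A$. Thus
\begin{equation}\label{small}
|g^j(J_i)|\le C\,|g^j(J_{i-1})|^{1+\alpha}\qquad(j\ge0,\ 2\le i\le k).
\end{equation}
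Since $\alpha(1+\alpha)^{k-2}\ge1$, we get $\sum_{j\ge0}|g^j(J_{k-1})|^\alpha\le C'\sum_{j\ge0}|g^j(J_1)|<\infty$. Hence the maps $g^j$ have uniformly bounded distortion on $J_{k-1}$, and the ratio $|g^j(J_k)|/|g^j(J_{k-1})|$ stays away from $0$. This contradicts (\ref{small}) for $i=k$. $\hfill\square$

\begin{lem}\label{derived}
{\em If $J_0\supset\cdots\supset J_{mk}$ is a block tower for $L$, then $J_0\supset J_k\supset\cdots\supset J_{mk}$ is a block tower for $L^{(1)}$.}
\end{lem}

\noindent{\bf Proof.} It suffices to treat $m=1$. Let $g_i$ preserve $J_{i-1}$ and displace $J_i$, and let $M:=\langle g_1,\dots,g_k\rangle$, which preserves $J_0$. If $M^{(1)}$ preserved $J_k$, it would preserve every $J_i$. We would then have $sg_1^j(J_i)=g_1^js(J_i)$ for all $s\in M$. This contradicts Lemma \ref{nest} for $g=g_1$ and $S=\{g_2,\dots,g_k\}$. $\hfill\square$

\begin{lem}\label{expo}
{\em If $J_0\supset\cdots\supset J_\ell$ is a block tower for $L$, then some finitely-generated $M\le L$ preserves $J_0$ and has exponential growth on the set $X$ of $M$-translates of $J_\ell$.}
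\end{lem}

\noindent{\bf Proof.} Let $M$ be generated by $\ell$ elements that realize the tower. As $\ell=k^k$, applying Lemma \ref{derived} $k$ times shows that some element of $M^{(k)}$ displaces $J_\ell$. For $0\le i\le k$, let $K_i$ be the component of $M^{(i)}$ containing $J_\ell$. It is the convex hull of the $M^{(i)}$-translates of $J_\ell$. Since $M^{(i)}$ is normal in $M$, the interval $K_i$ is a block for $M$, and $M^{(i)}$ preserves all its translates.

Suppose that $M$ has subexponential growth on $X$. By Rosset's theorem \cite{rosset}, in a finitely-generated group of subexponential growth every normal subgroup with solvable quotient is finitely generated. So there is a finite set $S_i\subset M^{(i)}$ such that $M_i:=\langle S_i\rangle$ and $M^{(i)}$ induce the same permutation group of $X$.

Let $i<k$. The interval $K_i$ is a component of $M_i$. It is of type I, for otherwise words of length $O(j)$ would produce $2^j$ disjoint translates of $J_\ell$. Hence $M_i^{(1)}$ has a fixed point in $K_i$. As $M_i^{(1)}$ and $M^{(i+1)}$ induce the same permutations of $X$, we obtain $K_{i+1}\ne K_i$. Therefore $M^{(i)}$ preserves no translate of $K_{i+1}$. These translates are convex hulls of subfamilies of $X$, so each of them is displaced by some element of $S_i$.

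Choose $g\in S_0$ displacing $K_1$, and let $S:=S_1\cup\cdots\cup S_{k-1}$. The intervals $K_1\supset\cdots\supset K_k$ now contradict Lemma \ref{nest}. $\hfill\square$

\subsection{Stabilizers inherit towers}

\begin{lem}\label{inherit1}
{\em Let $J_0\supset\cdots\supset J_{m\ell}$ be a block tower for $L$, and let $Z$ be any block for $L$. Then $\Stab_L(Z)$ has a block tower of height $m$ whose top is $J_0$ and whose bottom is an $L$-translate of $J_{m\ell}$.}
\end{lem}

\noindent{\bf Proof.} We use induction on $m$, the case $m=0$ being trivial. By Lemma \ref{expo} and Corollary \ref{stab}, there are $h,u\in L$ preserving $J_0$ such that $h$ preserves $Z$ and displaces $u(J_\ell)$. Apply the induction hypothesis to the block tower $u(J_\ell)\supset\cdots\supset u(J_{m\ell})$. Placing $J_0$ above the resulting tower adds one level, realized by $h$. $\hfill\square$

\begin{prop}\label{height}
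{\em No subgroup of $\Gamma$ has a block tower of height $d$.}
\end{prop}

\noindent{\bf Proof.} Suppose $G$ has one, and let $\Omega$ be the set of $G$-translates of its bottom. Let $\C_j$ consist of the pairs $(L,B)$ such that $L\le G$ has a block tower of height $\ell^{\,n(n-j)}$ with bottom $B\in\Omega$. Applying Lemma \ref{inherit1} $n$ times verifies the hypothesis of Lemma \ref{abert}. So $G$ does not satisfy $W$, which is absurd. $\hfill\square$

\medskip
Together with Lemma \ref{toblocks}, this gives the following.

\begin{cor}\label{conrad}
{\em If $L$ is Conradian at $x$, then $L^{(d+2)}$ fixes $x$, and $L$ has no tower of height $d+1$ whose bottom contains $x$.}
\end{cor}

\section{A Proof of Theorem B}

Let $H\le\Gamma$ be finitely generated and of type III on a component $I$, with minimal set $\Lambda$. We must show that its action on $I$ is affine in a suitable coordinate.

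We first find a hyperbolic fixed point, as in \cite{DKN}. Let $V\subset I$ be a compact interval whose interior meets $\Lambda$, and let $u,v\in H$ map $V$ to disjoint subintervals of $V$. Choose $s_1,s_2,\dots$ independently and uniformly in $\{u,v\}$. The expectation of $|s_j\cdots s_1(V)|^\alpha$ is at most $2^{-\alpha j}$, so these numbers are summable for some choice. For that choice, the maps $s_j\cdots s_1$ have bounded distortion on $V$, and their derivatives tend uniformly to $0$ there. One of them, $f$, is thus a contraction of $V$. Its fixed point $p$ lies in $\Lambda$, and $\lambda:=Df(p)<1$.

Let $B$ be the basin of attraction of $p$. By the H\"older condition, the product $\prod_{j\ge0}Df(f^j(x))/\lambda$ converges locally uniformly on $B$. Hence $\varphi:=\lim\lambda^{-j}(f^j-p)$ is a $C^1$ diffeomorphism from $B$ onto $\R$ that conjugates $f$ to $x\mapsto\lambda x$.

We will show that the action is affine if $p$ is not rigid for $H$, and that $p$ cannot be rigid.

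\subsection{The non-rigid case}

Assume that $p$ is not rigid. Identify $B$ with $\R$ by $\varphi$, and regard each $g\in H$ as a map defined on the interval $B\cap g^{-1}(B)$, which may be empty. Let $\G$ be the set of increasing homeomorphisms between open intervals of $\R$ that are, on each compact subinterval of their domain, uniform limits of elements of $H$. This set is closed under restriction, inversion, composition and locally uniform limits. By continuity,
\begin{equation}\label{locallaw}
W(a_1,a_2,\dots)(x)=x\quad\mbox{whenever all $a_i\in\G$ and the left side is defined.}
\end{equation}

\noindent{\bf Claim 1.} {\em $\G$ contains all translations of $\R$.}

\medskip
This is the renormalization of Nakai and Rebelo \cite{nakai,rebelo}. Let $(h_j)$ be infinitesimal at $0$, with radii $r_j$ and with $h_j(0)\ne0$. Given $\delta>0$, choose integers $m_j$ such that $\lambda\delta<\lambda^{-m_j}|h_j(0)|\le\delta$. Then $\lambda^{m_j}=o(r_j)$, so the derivatives of $f^{-m_j}h_jf^{m_j}$ tend to $1$ on compact sets. A subsequence converges to a nontrivial translation by at most $\delta$. The translations in $\G$ thus form a closed, non-discrete subgroup of $\R$, which proves the claim.

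\medskip
\noindent{\bf Claim 2.} {\em Every $g\in H$ is affine on its domain.}

\medskip
Suppose that $g$ is not. For $y$ in its domain, the maps $x\mapsto\lambda^{-j}\big(g(y+\lambda^jx)-g(y)\big)$ belong to $\G$ and converge to $x\mapsto Dg(y)\,x$. As $Dg$ is continuous and nonconstant, $\G$ contains all increasing affine maps. It therefore contains the local flows
$$x\mapsto g^{-1}(g(x)+t)\qquad\mbox{and}\qquad x\mapsto g^{-1}(e^tg(x)).$$
These are $C^1$ in $(t,x)$, with generating vector fields $1/Dg$ and $g/Dg$. The same holds with $g^{-1}$ in place of $g$. We distinguish two cases.

\medskip
\noindent-- {\em All four vector fields are polynomial.} Then $g$ and $g^{-1}$ are rational, so $g$ is a non-affine M\"obius map. The fields $1$, $x$ and $1/Dg$ form a basis of the Lie algebra of $\mathrm{PSL}(2,\R)$. Hence $\G$ contains the restriction to a fixed interval of every M\"obius map close to the identity. By (\ref{locallaw}) and analyticity, $W$ is a law of $\mathrm{PSL}(2,\R)$. This is impossible, since that group contains non-Abelian free groups.

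\medskip
\noindent-- {\em One of them, $Z$, is not polynomial on its domain $U$.} Conjugating by affine maps, we obtain local flows in $\G$, defined near $[0,1]$, with generators $\mu^{-1}Z(\mu x+c)$ for all $\mu>0$ and $c$ such that $[c,c+\mu]\subset U$. We claim that, for distinct points $x_0,\dots,x_j\in[0,1]$, the vectors $(Z(\mu x_i+c))_{i}$ span $\R^{j+1}$.

Otherwise there is $\sigma\ne0$ with $\sum_i\sigma_iZ(\mu x_i+c)=0$ for all such $\mu,c$. This identity persists, on a slightly smaller interval, for any mollification $\tilde Z$ of $Z$. By Vandermonde's determinant, $\sum_i\sigma_ix_i^e\ne0$ for some integer $0\le e\le j$. Differentiating $e$ times in $\mu$ and letting $\mu\to0$ gives $D^e\tilde Z=0$. Hence $Z$ is a limit of polynomials of bounded degree, and so is a polynomial. This is a contradiction.

Now compose $j+1$ of these flows with independent vectors, and apply the inverse function theorem to their times. We obtain maps $h\in\G$, arbitrarily close to the identity near $[0,1]$, that fix $x_0,\dots,x_{j-1}$ and send $x_j$ to any prescribed sufficiently close point.

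We use them as in the proof of Lemma \ref{abert}. Write $W=s_n\cdots s_1$, let $x_0:=1/2$, and start with all variables equal to the identity. Suppose that the points $x_0,\dots,x_j$ of the trajectory are distinct. Replacing the value $s$ of $s_{j+1}$ by $sh$ leaves them unchanged, and we can choose $h$ so that $x_{j+1}$ differs from all of them. The perturbations can be taken so small that the trajectory stays in $(0,1)$. At the end, $x_n\ne x_0$, which contradicts (\ref{locallaw}). This proves Claim 2.

\medskip
To conclude, exhaust $I$ by an increasing sequence of relatively compact open intervals $I_j$, and choose $u_j\in H$ with $u_j(I_j)\subset B$. By Claim 2, the charts $\varphi\circ u_j$ on $I_j$ differ by affine maps. After normalization they glue into an embedding $I\to\R$, in which every element of $H$ is affine. Its image is all of $\R$, since an affine group preserving a proper open interval preserves a Radon measure on it. Finally, Claim 1 gives $B\subset\Lambda$, so the action is minimal.

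\subsection{The rigid case}

Assume now that $p$ is rigid, and let $\Omega$ be its $H$-orbit. All points of $\Omega$ are rigid. We will reach a contradiction by applying Lemma \ref{abert} once more, with resilience in place of high towers. The first task is to find resilient subgroups on small intervals.

\begin{lem}\label{local}
{\em Let $L\le H$ be finitely generated and of type III on a component $I'$ containing a point $x\in\Omega$. Then some finitely-generated subgroup of $L$ is of type III on a component that is relatively compact in $I'$ and meets $Lx$.}
\end{lem}

\noindent{\bf Proof.} Suppose not. Then any subgroup of $L$ that preserves a relatively compact open interval $J\subset I'$ is Conradian at every point of $J\cap Lx$. Let $\bar L$ be the group induced by $L$ on the collapsed line $\R$, and let $X$ be the image of $Lx$, which is dense. Bounded open intervals lift to relatively compact open intervals meeting $Lx$, and towers lift to towers. Corollaries \ref{conrad} and \ref{stab} therefore give:

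\medskip
\noindent(a) If $P\le\bar L$ preserves a bounded open interval $J$, then $P^{(d+2)}$ is trivial on $J$, and $P$ has no tower of height $d+1$ contained in $J$.

\smallskip
\noindent(b) Every finite subset of $X$ has a nontrivial stabilizer in $\bar L$.

\medskip
For a nondegenerate compact interval $V$, let $R(V)$ be the subgroup of $\bar L$ that fixes $V$ pointwise. Since the action is contracting, each of these groups contains a conjugate of every other one.

\medskip
\noindent{\em Step 1. The groups $R(V)$ are nontrivial.} Otherwise, every nontrivial element moves some point in every open interval. Start with a bounded open interval $J_0$ with endpoints in $X$. Given $J_0,\dots,J_{i-1}$, use (b) to find $g_i\ne id$ fixing all their endpoints. It displaces some interval $J_i\subset J_{i-1}$ with endpoints in $X$. All the $g_i$ preserve $J_0$, so the resulting towers contradict (a).

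\medskip
\noindent{\em Step 2. All components of $R(V)$ are bounded.} Suppose that some $R(V)$ has a component of the form $(c,\infty)$; the other case is symmetric. Then every $R(V)$ has one. For all $j$, let $\C_j$ consist of the pairs $(R(V),y)$ with $y$ in that component. Given such a pair and a finite set $F$, choose $V^*\supset F$. The orbit $R(V)y$ is unbounded above, so it meets the component of $R(V^*)$ adjacent to $+\infty$. By Lemma \ref{abert}, $\bar L$ does not satisfy $W$, which is absurd.

\medskip
\noindent{\em Step 3. Conclusion.} We use commuting subgroups to find fixed points, in the spirit of \cite{BMRT-lam}. By Step 2 and (a), the groups $R(V)$ are solvable. They all have the same derived length $e$, and $e\ge1$ by Step 1. The groups $A(V):=R(V)^{(e-1)}$ are nontrivial and Abelian. They satisfy $gA(V)g^{-1}=A(g(V))$, and $A(V^*)\le A(V)$ when $V^*\supset V$. Together they generate a nontrivial normal subgroup $N$ of $\bar L$. By minimality, $N$ has no global fixed point.

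We claim that every finitely-generated $P\le N$ has fixed points arbitrarily close to $-\infty$. We have $P\le\langle A(V_1),\dots,A(V_m)\rangle$ for some intervals $V_i$. Let $V$ contain all of them, and let $E(V)$ be the connected component of the fixed point set of $A(V)$ that contains $V$. Each $A(V_i)$ centralizes $A(V)$ and fixes $V_i\subset E(V)$, so it preserves $E(V)$. If $E(V)$ is bounded below for every such $V$, the left endpoints of these intervals are the required fixed points. Otherwise some $A(V)$ is trivial near $-\infty$. Each $A(V_i)$ lies in a conjugate of it, so $P$ is trivial near $-\infty$ as well. This proves the claim. The same holds at $+\infty$, so all components of $P$ are bounded.

We now build a tower from the bottom up. Let $J_{d+1}$ be any bounded open interval. Given a bounded $J_i$, choose $g_i\in N$ displacing it, which is possible because the orbits of $N$ are unbounded. Let $J_{i-1}$ be the component of $g_i$ containing $J_i$, which is again bounded. The tower $J_0\supset\cdots\supset J_{d+1}$ lies in a bounded component of $\langle g_1,\dots,g_{d+1}\rangle$. This contradicts (a). $\hfill\square$

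\begin{lem}\label{inherit2}
{\em If $L\le H$ is resilient at $x\in\Omega$, and $z\in\Omega$, then $\Stab_L(z)$ is resilient at some point of $Lx$.}
\end{lem}

\noindent{\bf Proof.} By Corollary \ref{conrad}, it suffices to prove the following for every $m$. {\em If $L\le H$ is finitely generated and of type III on a component $I'$ containing $x\in\Omega$, then $\Stab_L(z)$ has a tower of height $m$ whose top is $I'$ and whose bottom meets $Lx$.}

This is trivial for $m=0$, and we proceed by induction. The group $L$ has exponential growth on its minimal set $\Lambda'\subset I'$. By Corollary \ref{stab}, some $h\in\Stab_L(z)$ moves a point of $\Lambda'$, and hence displaces an open interval $V\subset I'$ meeting $\Lambda'$. By Lemma \ref{local} and contraction, some finitely-generated $M\le L$ is of type III on a component $I''\subset V$ containing a point $x'\in Lx$. By induction, $\Stab_M(z)$ has a tower of height $m-1$ with top $I''$ whose bottom meets $Mx'\subset Lx$. Placing $I'$ above it adds one level, realized by $h$. $\hfill\square$

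\medskip
For all $j$, let $\C_j$ consist of the pairs $(L,x)$ such that $L\le H$ is resilient at $x\in\Omega$. This family contains $(H,p)$. Repeated use of Lemma \ref{inherit2} verifies the hypothesis of Lemma \ref{abert}, so $H$ does not satisfy $W$. This contradiction shows that $p$ is not rigid, and completes the proof of Theorem B.

\section{A Proof of Theorem A}

Suppose that $\Gamma^{(d+2)}$ moves a point $x$. Let $M\le\Gamma$ be any finitely-generated subgroup such that $M^{(2)}$ moves $x$. The affine group is metabelian, so by Theorem B the group $M$ is of type I on its component containing $x$. Lemma \ref{toblocks}(ii) then gives a block tower of height $d$ for $\Gamma$, which contradicts Proposition \ref{height}. Hence $\Gamma$ is solvable, of derived length at most $d+2=k^{kn^2}+2$.

Finally, consider a subgroup of $\Diff^{1+\alpha}_+(\mathrm S^1)$ satisfying a law of length $n$. It has no non-Abelian free subgroup, so it preserves a probability measure \cite{margulis}. The rotation number is then a homomorphism, and the commutator subgroup fixes the support of the measure pointwise. Cutting the circle at a point of this support embeds the commutator subgroup into $\Diff^{1+\alpha}_+([0,1])$. The derived length is therefore at most $d+3$. $\hfill\square$

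\end{document}
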